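# Grassmannian integrals and the homology of Torelli and level subgroups

Claude

*Autonomous unpublished manuscript*

*Abstract:* We prove a criterion for a functor on symplectic modules to be polynomial, phrased in the language of Djament's Grassmannian functor categories. We apply it to the Torelli group and to all level subgroups of the mapping class group of a surface with one boundary component. Their $k$-th integral homology is a polynomial functor of degree exactly $3k$, in an explicit range of genera independent of the level. We then settle the modular periodicity conjecture of Church and Farb for level $p$ mapping class groups. It is false as stated, and true when the period $p$ is replaced by an explicit power of $p$.

*Mathematics subject classification:* 18A25, 20J05, 57K20. Secondary: 20C33, 55P47.

*Keywords:* functor categories, polynomial functors, Torelli groups, level structures, modular representations.

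**Contents.** Introduction. **I. Preliminaries:** 1. The category $\mathcal F$. **II. Symplectic Grassmannian categories:** 2. The categories $\mathcal F_{\mathbf{Pl},a}$; 3. The polynomiality criterion. **III. Applications:** 4. The functors $\mathcal H_k$; 5. The Church–Farb conjecture. **Appendix:** Results quoted.

## Introduction

The homology of congruence subgroups of general linear groups does not stabilize with the rank, but it depends polynomially on it ([CEFN], [CMNR], [Dj2]). We prove the corresponding statement for mapping class groups, with integer coefficients.

We test polynomiality against an analogue of a construction from Djament's work on Grassmannian functor categories [Dj1]. There, a functor becomes more accessible over a larger source category, whose objects carry a marked subobject, and one returns by summing over all markings. This *integral* is self-dual, a property that resembles the duality of permutation modules used in Lemma 3.1.

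Let $\Sigma_g$ be the compact oriented surface of genus $g$ with one boundary component, and $\mathrm{Mod}_g$ its mapping class group. Fix $\ell\in\{0,2,3,\dots\}$ and put
$$V_g=H_1(\Sigma_g;\mathbb Z/\ell),\qquad G_g=Sp(V_g),\qquad \Gamma_g(\ell)=\ker(\mathrm{Mod}_g\twoheadrightarrow G_g).$$
Thus $\Gamma_g(0)$ is the Torelli group.

The rational homology of these groups is understood in large genus. Putman [Pu2] treated $\ell\ge2$. For $\ell=0$, Gaifullin [Ga] recently proved that $H_k(\Gamma_g(0);\mathbb Z)$ is finitely generated for $g\ge k+2$. Combining this with the work of Kupers and Randal-Williams [KRW], he obtained rational representation stability.

These results do not say how the torsion varies with $g$. For $\ell=0$, integral central stability was known for $k\le2$ ([Jo], [MPW], [Ba]). For $\ell\ge2$, Putman and Sam [PS] proved it for all $k$, but their theorem gives no range and allows exponential growth. Miller and Wilson [MW] found ranges in characteristic zero.

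For $\ell=p$ prime, the simple $\mathbb F_p[G_g]$-modules $L_g(\lambda)$ are indexed by the $p$-restricted partitions with at most $g$ parts. A sequence of representations is *uniformly stably periodic with period $q$* if, for all large $g$, the stabilization map is injective, its image generates the target, and the composition multiplicity of each $L_g(\lambda)$ depends only on $g$ modulo $q$.

**Conjecture 1** (Church–Farb [CF, Conjecture 8.5]). *For every $k$, the $k$-th homology of $\Gamma_g(p)$ is uniformly stably periodic with period $p$.*

The case $k=1$ is treated in [CF] and [Le]. The conjecture is written in [CF] with integer coefficients, although these groups are not in general $\mathbb F_p$-vector spaces. We therefore consider three readings: homology with coefficients in $\mathbb F_p$, integral homology modulo $p$, and the $p$-primary torsion of integral homology.

Let $\mathcal S$ be the category of symplectic modules isomorphic to some $V_g$, with form-preserving linear maps. Let $\Bbbk$ be $\mathbb Z$ or a quotient of it, and let $\mathcal F$ be the category of functors from $\mathcal S$ to $\Bbbk$-modules. The groups $H_k(\Gamma_g(\ell);\Bbbk)$ form an object $\mathcal H_k$ of $\mathcal F$. The *difference functor* is
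$$\Delta M(V)=\operatorname{coker}\big(M(V)\to M(V_1\oplus V)\big).$$

**Definition 2.** A functor $M$ is *polynomial of degree $\le d$ from genus $r$* if, for all $g\ge r$, we have $\Delta^{d+1}M(V_g)=0$ and the maps $\Delta^jM(V_g)\to\Delta^jM(V_{g+1})$ are injective for $0\le j\le d$.

Our main result is the following.

**Theorem 3.** *For all $\ell$, $\Bbbk$ and $k$, the functor $\mathcal H_k$ is centrally stable and polynomial of degree $\le3k$ from genus $300^{k+1}$. Modulo functors of degree $<3k$, it is isomorphic to $V\mapsto\Lambda^k(\Lambda^3V)\otimes\Bbbk$.*

Central stability is recalled in §2.2, and the last sentence is made precise in §1.2.

**Corollary 4.** *Let $k\ge1$.*

1. *For every field $K$, the dimension of $H_k(\Gamma_g(\ell);K)$ is a polynomial in $g$ for $g\ge300^{k+1}$. If $\ell=0$ in $K$, its leading term is $(4g^3/3)^k/k!$.*
2. *A single positive integer, depending only on $k$ and $\ell$, kills the torsion of $H_k(\Gamma_g(\ell);\mathbb Z)$ for all $g\ge k+2$.*
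3. *For $\ell\ge2$, the groups $H_k(\Gamma_g(\ell);\mathbb Z[1/\ell])$ stabilize from genus $300^{k+1}$. Their stable value is the $\mathbb Z[1/\ell]$-homology of the homotopy fibre of $B\mathrm{Mod}_\infty^+\to BSp_\infty(\mathbb Z/\ell)^+$.*

**Theorem 5.** *In each of the three readings:*

1. *the $k$-th homology of $\Gamma_g(p)$ is uniformly stably periodic with period $q$, for any power $q$ of $p$ such that $2q>3k$;*
2. *for $p=3$ and $k=2$, the multiplicity of the trivial module has least eventual period $9$.*

*Thus Conjecture 1 holds for $3k<2p$ and is false in general.*

To prove Theorem 3, we mark each symplectic module with an embedding of $V_a$. This gives a larger functor category, a pullback $\iota_a$ and an integral $\omega_a$. The stable coinvariants of the functors $\omega_a\iota_aM$ assemble, as $a$ varies, into a functor $B_0M$. Our criterion (Theorem 3.4) says that, under finiteness hypotheses, $M$ is polynomial as soon as $B_0M$ is. For $M=\mathcal H_k$, the functor $B_0M$ is controlled by the Madsen–Weiss theorem in the form due to Galatius and Randal-Williams [GRW].

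The closest earlier arguments are rational. In [KRW], the algebraic part of the cohomology of Torelli groups is recovered from stable cohomology with tensor coefficients, using semisimplicity. Stabilizers of markings are Putman's partial Torelli groups [Pu1], which he uses in [Pu2]. Here the duality of the integral takes the place of semisimplicity.

The case $\ell=0$ uses the finite generation theorem of [Ga]; the case $\ell\ge2$, including Theorem 5, does not. We make no attempt to optimize the range.

**Organization of the article.** Section 1 concerns polynomial functors on $\mathcal S$. Section 2 introduces the integrals, and Section 3 proves the criterion. Section 4 proves Theorem 3 and Corollary 4, and Section 5 proves Theorem 5. The appendix states the results that we quote.

### Notation and conventions

1. **Fundamental.** Sums of symplectic modules are orthogonal. We regard $G_{g-a}\subset G_g$ as the pointwise stabilizer of $V_a$. The index $\infty$ denotes a colimit over the genus.
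2. **Frequently used.** Homology has coefficients in $\Bbbk$ unless otherwise stated. Exterior powers are taken over $\mathbb Z$.
3. **Secondary.** An FI-module is a functor on finite sets and injections. Each $M\in\mathcal F$ has an underlying FI-module $I\mapsto M(V_1^{\oplus I})$.

# Part I. Preliminaries

We first record some elementary symplectic algebra. We then compare Definition 2 with a weaker notion that behaves well in spectral sequences.

## 1. The category $\mathcal F$

### 1.1. Generalities

The orthogonal $u^\perp$ of the image of a morphism $u:V_a\to V_g$ is isomorphic to $V_{g-a}$. Hence $G_g$ acts transitively on these morphisms.

Put $P_a=\Bbbk[\hom_{\mathcal S}(V_a,-)]$. A functor is *generated in genus $\le c$* if it is a quotient of a direct sum of functors $P_a$ with $a\le c$. It is *presented in genus $\le c$* if it is the cokernel of a map between two such sums. We write $\tau^aM(V)=M(V_a\oplus V)$.

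**Lemma 1.1.**

1. *For $g\ge n$, every $G_g$-orbit in $(V_g)^n$ meets $(V_n)^n$.*
2. *For $g\ge3n$, the map $(V_g)^n/G_g\to(V_{g+1})^n/G_{g+1}$ is bijective.*

*Proof.* By lifting, it suffices to prove 1 over $\mathbb Z$. The first vector is a multiple of a primitive vector, so it can be moved into $V_1$. Project the others to $V_1^\perp$ and use induction.

Surjectivity in 2 follows. For injectivity, let $\gamma y=y'$ with $\gamma\in G_{g+1}$. By 1 we may assume $y,y'\in(V_n)^n$. Apply 1 to the projections to $V_n^\perp$ of a basis of $\gamma V_n$. After multiplying $\gamma$ on the left by an element fixing $V_n$, we get $\gamma V_n\subset V_{3n}$. Then $\gamma|_{V_n}$ extends to an element of $Sp(V_{3n})$. ∎

**Corollary 1.2.** *If $M$ is generated in genus $\le c$, then $\tau^aM$ and $\Delta^aM$ are generated in genus $\le2c$ for every $a$.*

*Proof.* For a morphism $V_b\to V_a\oplus V$, the projection of the image to $V$ lies in a symplectic submodule of genus $\le2b$. This treats $\tau^aM$, of which $\Delta^aM$ is a quotient. ∎

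### 1.2. Polynomial functors

Explicitly, $\Delta^aM(V)$ is the quotient of $M(V_a\oplus V)$ by the images of the $a$ maps that omit one plane of $V_a$.

**Definition 1.3** ([DV]). A functor $M$ is *stably zero* if $M(V_\infty)=0$, and *torsion-free* if it sends all morphisms to injections. For $d\ge-1$, let $\mathcal Pol_d$ be the category of functors $M$ such that $\Delta^{d+1}M$ is stably zero.

The kernel of $M\to\tau M$ is stably zero. By the snake lemma, $\Delta$ is exact modulo stably zero functors. Hence $\mathcal Pol_d$ is closed under subquotients and extensions. We write $M\equiv_dN$ when $M$ and $N$ are isomorphic in $\mathcal F/\mathcal Pol_{d-1}$. The last assertion of Theorem 3 means $\mathcal H_k\equiv_{3k}\Lambda^k\Lambda^3\otimes\Bbbk$.

**Lemma 1.4.** *Suppose that $\Delta^{d+1}M(V_g)=0$ for $g\ge r$. Then the FI-module $M$ is generated in degree $\le r+d$. If $M$ is torsion-free, it is polynomial of degree $\le d$ from genus $2(r+d)+1$.*

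*Proof.* The first assertion follows from the description of $\Delta^{d+1}$. The FI-module $\tau M$ is then also generated in degree $\le r+d$. If $M$ is torsion-free, Theorem A.1(1) applies to $M\subset\tau M$. It says that $\Delta^aM(V_g)\to\Delta^aM(V_{g+1})$ is injective whenever $g+a>2(r+d)$. ∎

Call $M$ *FI-finite* if its truncation to genera $\ge r$ is a finitely generated FI-module for some $r$. By Lemma 1.4, this holds if $M$ is polynomial from some genus and has finitely generated values in large genus.

**Lemma 1.5.** *Subquotients of FI-finite functors are FI-finite. An FI-finite object of $\mathcal Pol_d$ is polynomial of degree $\le d$ from some genus.*

*Proof.* The first assertion is Theorem A.1(2). Since $\tau$ preserves FI-finiteness, $\Delta^{d+1}M$ and the kernels of $\Delta^jM\to\tau\Delta^jM$ are FI-finite. They are stably zero, so they vanish in large genus. ∎

# Part II. Symplectic Grassmannian categories

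The integrals defined in this part serve twice. They form a complex that measures generators and relations, and their stable homology detects polynomiality.

## 2. The categories $\mathcal F_{\mathbf{Pl},a}$

### 2.1. The fundamental functors

We follow the constructions and notation of [Dj1, §§3.1, 5.1 and 8].

**Definition 2.1.** Let $\mathcal F_{\mathbf{Pl},a}$ be the category of functors on pairs $(V,u:V_a\to V)$, where morphisms of pairs are required to commute with $u$. Define $\iota_a,\kappa_a:\mathcal F\to\mathcal F_{\mathbf{Pl},a}$ and the *integral* $\omega_a:\mathcal F_{\mathbf{Pl},a}\to\mathcal F$ by
$$\iota_aM(V,u)=M(V),\qquad\kappa_aM(V,u)=M(u^\perp),\qquad\omega_aX(V)=\bigoplus_{u:V_a\to V}X(V,u).$$

These functors are exact, $\omega_a$ is left adjoint to $\iota_a$, and $\omega_a\iota_aM=M\otimes P_a$. In particular $\omega_a(\Bbbk)=P_a$. The $G_{a+g}$-module $\omega_aX(V_{a+g})$ is induced from $G_g$.

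### 2.2. The canonical complex

Put $C_nM=\omega_n\kappa_nM$, so that $C_0M=M$. The alternating sum of the maps forgetting one plane of $V_n$ makes $C_\bullet M$ a complex. We denote its homology by $h_nM$. Up to a shift, this is the central stability homology of [PS] and [MPW]. We call $M$ *centrally stable from genus $c$* if $h_0M(V_g)=h_1M(V_g)=0$ for $g\ge c$.

**Lemma 2.2.** *A functor that is centrally stable from genus $c$ is presented in genus $\le c$.*

*Proof.* The vanishing of $h_0M$ shows that $M$ is generated in genus $\le c$. Keeping only the relations of genus $\le c$ gives a functor $M'$ presented in genus $\le c$, and an epimorphism $M'\to M$ that is bijective in those genera.

Let $g>c$, and assume bijectivity below $g$. Then $C_nM'(V_g)=C_nM(V_g)$ for $n=1,2$. The identity of $M(V_g)=\operatorname{coker}(C_2M\to C_1M)(V_g)$ therefore factors through a surjection onto $M'(V_g)$. This gives bijectivity in genus $g$. ∎

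The next result and its method are due to Miller, Patzt and Wilson [MPW]; see also [MPP]. We include the proof to fix the bound.

**Proposition 2.3.** *If $M$ is polynomial of degree $\le d$ from genus $r$, then $h_nM(V_g)=0$ for $g\ge r+d+2n+4$.*

*Proof.* We use induction on $d$, then on $n$. The case $d=-1$ is clear. Put $V=V_g$ and consider the bicomplex $D_{i,j}=\bigoplus M(u^\perp)$, summed over the pairs $u:V_i\to V$, $v:V_j\to V$ with orthogonal images.

For fixed $u$, it is $M(u^\perp)\otimes C_\bullet(\Bbbk)(u^\perp)$. By Theorem A.2(1), this has no homology in degree $j$ when $g-i\ge2j+3$. So the total complex has no homology in degree $n$.

Fixing $v$ instead gives a spectral sequence with
$$E^1_{i,j}=\bigoplus_{v:V_j\to V}h_i(\tau^jM)(v^\perp).$$
The sequences $0\to\tau^tM\to\tau^{t+1}M\to\tau^t\Delta M\to0$ are exact in genus $\ge r$. By induction on $d$, the map $h_iM\to h_i\tau^jM$ is therefore onto in genus $\ge r+d+2i+3$.

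This applies to every term $E^1_{n+1-j,j}$ with $j\ge1$, and these are the sources of the differentials reaching $E_{n,0}$. For $j\ge2$ they vanish by induction on $n$. Hence $h_nM(V)$ is spanned by the images of the groups $h_nM(v^\perp)$, for $v:V_1\to V$. These images are zero, since $u\mapsto(v,u)$ is a null-homotopy of $C_\bullet M(v^\perp)\to C_\bullet M(V)$. ∎

### 2.3. Stable homology of the integrals

**Definition 2.4.** For $M\in\mathcal F$, define $B_sM\in\mathcal F$ by
$$B_sM(V)=\operatorname*{colim}_gH_s\big(G_g;M(V\oplus V_g)\big).$$

By Shapiro's lemma, $B_sM(V_a)$ is the stable homology of the symplectic groups with coefficients in $\omega_a\iota_aM$.

**Proposition 2.5.**

1. *The functor $B_sM$ is torsion-free. It is zero if $M$ is stably zero.*
2. *We have $\Delta B_s\simeq B_s\Delta$. In particular $B_s$ preserves $\mathcal Pol_d$.*
3. *If $M\in\mathcal Pol_d$ with $d\ge0$, then $M\equiv_dB_0M$. If $d=0$, then $G_\infty$ acts trivially on $M(V_\infty)$.*
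4. *If $M$ is presented in genus $\le c$, then $H_0(G_g;M(V\oplus V_g))\to B_0M(V)$ is bijective for all $V$ and all $g\ge6c$.*

*Proof.* 1. The composite
$$H_s(G_g;M(V\oplus V_g))\to H_s(G_g;M(V_1\oplus V\oplus V_g))\to H_s(Sp(V_1\oplus V_g);M(V_1\oplus V\oplus V_g))$$
is, up to conjugation, the transition map defining $B_sM(V)$. So $B_sM\to\tau B_sM$ is injective. The second claim is clear.

2\. The sequence $0\to M\to\tau M\to\Delta M\to0$ is exact on $V\oplus V_\infty$. By 1, its long exact homology sequence breaks into short exact sequences.

3\. By 2, we may apply $\Delta^d$ and assume $d=0$. Then $M(V_\infty)\to M(V\oplus V_\infty)$ is bijective for every $V$, so $Sp(V)$ acts trivially on the target. Thus $G_\infty$ acts trivially on $M(V_\infty)$, and $B_0M$ is constant with this value. The natural map $M\to B_0M$ has stably zero kernel and cokernel.

4\. By right exactness we may take $M=P_b$ with $b\le c$. A morphism $V_b\to V\oplus V_g$ consists of a linear map $x:V_b\to V$ and an element of $(V_g)^{2b}$ whose Gram matrix is prescribed by $x$. Apply Lemma 1.1(2). ∎

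## 3. The polynomiality criterion

### 3.1. A duality property of $\omega_a$

**Lemma 3.1.** *Suppose that $\ell\ge2$ is squarefree and that $\Bbbk=\mathbb F_p$, for any prime $p$. Every simple quotient of the $G_h$-module $\omega_a(\Bbbk)(V_h)$ is isomorphic to a submodule of it.*

*Proof.* The module $P=\omega_a(\Bbbk)(V_h)=\mathbb F_p[G_h/G_{h-a}]$ is self-dual. Let $\delta$ act by $\mathrm{diag}(1,-1)$ on each standard plane. It normalizes $G_h$ and $G_{h-a}$, so the twist $P^\delta$ is isomorphic to $P$.

The group $G_h$ is a product of symplectic groups over prime fields. By Theorem A.5(2), $\gamma^{-1}$ is conjugate in $G_h$ to $\delta\gamma\delta^{-1}$ for every $\gamma$. The Brauer–Nesbitt theorem gives $S^*\simeq S^\delta$ for every simple module $S$. Twisting and dualizing a surjection $P\to S$ thus yields an injection $S\to P$. ∎

*Remark.* In [Dj1, §§6.2 and 13.2], self-duality identifies a right adjoint with an integral. We need only the self-duality of a permutation module, one genus at a time. The use of $\delta$ to describe contragredients is classical; see [MVW].

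**Proposition 3.2.** *Let $\ell$ be arbitrary, $c\ge1$ and $g\ge3c$. Let $L$ be a nonzero $G_g$-module that is finitely generated as an abelian group, and generated as a module by vectors fixed by $G_{g-c}$. Then $H_0(G_{g-3c};L)\ne0$.*

*Proof.* Replace $L$ by a nonzero quotient $L/pL$, with $p$ prime. It is finite, so the action factors through $Sp_{2g}(\mathbb Z/m)$ for some $m\ge2$. For $\ell=0$ this is Theorem A.5(1). We may therefore assume $\ell=m$.

Let $m_0$ be the product of the primes dividing $m$, and let $N$ be the kernel of $G_{g-c}\to Sp_{2(g-c)}(\mathbb Z/m_0)$. Then $N=N_p\times N'$, with $N_p$ a $p$-group and $N'$ of order prime to $p$. By hypothesis $L^{N'}\neq0$, so $L_{N'}\ne0$. Since $N_p$ is a $p$-group, $L_N\neq0$. Let $S$ be a simple quotient of the $Sp_{2(g-c)}(\mathbb Z/m_0)$-module $L_N$.

The module $L$ is spanned by vectors each of which is fixed by the pointwise stabilizer of some symplectic submodule $U$ of genus $c$. By Lemma 1.1, $U\subset V_c\oplus U'$ for a symplectic submodule $U'\subset V_c^\perp$ of genus $2c$. So each such vector is fixed by a $G_{g-c}$-conjugate of $G_{g-3c}$.

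One of these vectors survives in $S$. Thus $S$ is a quotient of $\omega_{2c}(\mathbb F_p)(V_{g-c})$, formed at level $m_0$. By Lemma 3.1 it embeds in this permutation module. It therefore has a nonzero $G_{g-3c}$-invariant linear form, and so does $L$. ∎

### 3.2. Main results

**Proposition 3.3.** *Let $c\ge1$ and $m\ge0$. Suppose that $M$ is presented in genus $\le c$, that $M(V_g)$ is finitely generated for $g\ge c$, and that $B_0M\in\mathcal Pol_{m-1}$. Then $\Delta^mM(V_g)=0$ for $g\ge12c$.*

*Proof.* The functor $\Delta^mB_0M\simeq B_0\Delta^mM$ is stably zero and torsion-free, so it is zero. Write $V_g=V_{6c}\oplus V_{g-6c}$. Coinvariants commute with the cokernel defining $\Delta^m$, so Proposition 2.5(4) gives
$$H_0\big(G_{g-6c};\Delta^mM(V_g)\big)\simeq\Delta^mB_0M(V_{6c})=0.$$
By Corollary 1.2, $\Delta^mM(V_g)$ is generated by vectors fixed by $G_{g-2c}$. Proposition 3.2, with $2c$ in place of $c$, shows that it is zero. ∎

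**Theorem 3.4.** *Let $c\ge1$ and $d\ge0$. Suppose that $M$ is centrally stable from genus $c$ and that $M(V_g)$ is finitely generated for $g\ge c$. If $B_0M\in\mathcal Pol_d$, then $M$ is polynomial of degree $\le d$ from genus $288c+36d+108$.*

*Proof.* By Lemma 2.2 and Proposition 3.3, $\Delta^{d+1}M$ vanishes from genus $12c$. Let $T$ be the largest stably zero subfunctor of $M$. Then $M/T$ is torsion-free, and $\Delta^{d+1}(M/T)$ also vanishes from genus $12c$. By Lemma 1.4, $M/T$ is polynomial of degree $\le d$ from genus $24c+2d+1$.

Put $c'=24c+3d+9$. By Proposition 2.3, $h_1(M/T)$ and $h_2(M/T)$ vanish from genus $c'$. The exact sequences
$$h_{n+1}(M/T)\to h_nT\to h_nM$$
show that $T$ is centrally stable from genus $c'$, hence presented in genus $\le c'$. Since $B_0T=0$, Proposition 3.3 with $m=0$ shows that $T$ vanishes from genus $12c'$. From that genus on, $M$ agrees with $M/T$. ∎

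# Part III. Applications

We verify the hypotheses of Theorem 3.4 for $\mathcal H_k$ by induction on $k$. One spectral sequence gives central stability, and another controls $B_0\mathcal H_k$. We then pass to composition factors.

## 4. The functors $\mathcal H_k$

### 4.1. Two spectral sequences

Every morphism $u:V_a\to V_b$ is induced by an embedding $\Sigma_a\to\Sigma_b$, namely the standard inclusion followed by a diffeomorphism fixing the boundary. Since $\mathrm{Mod}_{b-a}\to G_{b-a}$ is onto, two such embeddings for the same $u$ differ by an element of $\Gamma_b(\ell)$. They therefore induce the same map on the homology of level subgroups. This defines $\mathcal H_k$, as in [PS].

**Proposition 4.1** (cf. [PS], [MPW]). *For each $g$ there is a spectral sequence with $E^2_{i,j}=h_i\mathcal H_j(V_g)$, and with $E^\infty_{i,j}=0$ when $g\ge2(i+j)+1$.*

*Proof.* Take the $\Gamma_g(\ell)$-equivariant homology of the augmented complex of tethered tori (Theorem A.2(2)). The orbits of $(i-1)$-simplices are the morphisms $u:V_i\to V_g$, and the stabilizers are the level subgroups of the complementary surfaces. So $E^1_{\bullet,j}=C_\bullet\mathcal H_j(V_g)$. The vanishing follows from the connectivity. ∎

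Let $\Pi_a$ be the colimit over $g$ of the subgroups of $\mathrm{Mod}_{a+g}$ that fix $V_a\subset V_a\oplus V_g$ pointwise. Put $\mathcal T_k(V_a)=H_k(\Pi_a)$. By Shapiro's lemma, this is the stable homology of mapping class groups with coefficients in $\omega_a(\Bbbk)$.

We take the embeddings above to be the identity on the boundary arc along which further handles are attached. They then induce maps between the extensions
$$1\to\Gamma_{a+\infty}(\ell)\to\Pi_a\to G_\infty\to1,$$
well defined up to conjugation by $\Gamma_b(\ell)$. So $\mathcal T_k$ is a functor, and we obtain a Hochschild–Serre spectral sequence in $\mathcal F$:
$$E^2_{s,t}=B_s\mathcal H_t\Longrightarrow\mathcal T_{s+t}.\tag{1}$$

**Proposition 4.2.** *We have $\mathcal T_k\in\mathcal Pol_{3k}$ and $\mathcal T_k\equiv_{3k}\Lambda^k\Lambda^3\otimes\Bbbk$.*

*Proof.* We may assume $k\geq1$. For an abelian group $A$, put $Y(A)=\Omega_0^\infty(MTSO(2)\wedge BA_+)$.

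A mapping class fixes $V_a$ pointwise exactly when it preserves the surjection $H_1(\Sigma_{a+g};\mathbb Z)\to V_a$ given by orthogonal projection. Theorem A.4 therefore gives $\mathcal T_k(V_a)\simeq H_k(Y(V_a))$.

This isomorphism is natural on $\mathcal S$. Indeed, a morphism $u$ acts on families of marked surfaces by composing the map to $BV_a$ with $Bu$, and then gluing on a fixed marked cobordism. Under the Pontryagin–Thom map, the first operation becomes $Y(u)$ and the second a translation of components.

For a functor $F$ on abelian groups, let $cr_nF(A_1,\dots,A_n)$ be the quotient of $F(\bigoplus A_i)$ by the images of the sums omitting one term. Then
$$\Delta^nF(V)=cr_nF(V_1,\dots,V_1)\oplus cr_{n+1}F(V_1,\dots,V_1,V).$$
So it suffices to study the cross-effects of $H_k(Y(-))$.

The stable splitting of a product gives
$$Y(A_1\oplus\dots\oplus A_n)\simeq\prod_{I\subset\{1,\dots,n\}}Y_I,\qquad Y_I=\Omega_0^\infty\Big(MTSO(2)\wedge\bigwedge_{i\in I}BA_i\Big).$$
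Omitting $A_i$ corresponds to keeping the factors with $i\notin I$. Hence the $n$-th cross-effect is the sum of the groups $\widetilde H_k(\bigwedge_{I\in\mathcal I}Y_I)$, over the sets $\mathcal I$ of subsets that cover $\{1,\dots,n\}$.

The lowest homotopy group of $MTSO(2)$ is $\pi_{-2}=\mathbb Z$. So $Y_I$ has no reduced homology below degree $\nu_I=\max(1,|I|-2)$. We have $\nu_I\ge|I|/3$, with equality only for $|I|=3$. In that case $\pi_1Y_I=\bigotimes_{i\in I}A_i$.

A nonzero summand therefore requires $k\ge\sum\nu_I\ge n/3$. Thus $cr_n=0$ for $n>3k$. For $n=3k$, we get one copy of $\Bbbk\otimes A_1\otimes\dots\otimes A_{3k}$ for each partition into triples.

Finally, the Thom class gives a natural homomorphism $\pi_1Y(A)\to H_3(A;\mathbb Z)$. It is bijective on the summands with $|I|=3$. Together with Pontryagin products, it yields natural maps
$$H_k(Y(A))\longrightarrow H_k\big(K(H_3(A;\mathbb Z),1)\big)\longleftarrow\Lambda^k(\Lambda^3A)\otimes\Bbbk .$$
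The same count applies to the other two functors. Their cross-effects vanish for $n>3k$, and for $n=3k$ both maps identify the summands indexed by partitions into triples. So both maps become isomorphisms after applying $\Delta^{3k}$. ∎

### 4.2. Main results

*Proof of Theorem 3.* The functor $\mathcal H_0$ is constant, and Proposition 2.3 gives its central stability. Let $k\ge1$ and assume the theorem in lower degrees. Put $r=300^k$ and $c=r+3k+7$.

For $j<k$ and $i\le k+2-j$, we have $r+3j+2i+4\le c$. By Proposition 2.3, $h_i\mathcal H_j(V_g)=0$ for $g\ge c$. In Proposition 4.1, no nonzero differential then enters or leaves $E_{0,k}$ or $E_{1,k}$ from the second page on. Both terms vanish at $E^\infty$. Hence $\mathcal H_k$ is centrally stable from genus $c$.

The groups $\mathcal H_k(V_g)$ are finitely generated for $g\ge c$. For $\ell\ge2$, this holds because $\Gamma_g(\ell)$ has finite index in $\mathrm{Mod}_g$, which is of type $FP_\infty$. For $\ell=0$, use Theorem A.3 and universal coefficients.

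In (1), all terms with $t<k$ lie in $\mathcal Pol_{3k-3}$, by Proposition 2.5(2). So the edge map $B_0\mathcal H_k\to\mathcal T_k$ has kernel and cokernel in $\mathcal Pol_{3k-3}$. Proposition 4.2 gives $B_0\mathcal H_k\in\mathcal Pol_{3k}$.

By Theorem 3.4, $\mathcal H_k$ is polynomial of degree $\le3k$ from genus
$$288c+108k+108=288\cdot300^k+972k+2124\le300^{k+1}.$$
Proposition 2.5(3) now applies and gives
$$\mathcal H_k\equiv_{3k}B_0\mathcal H_k\equiv_{3k}\mathcal T_k\equiv_{3k}\Lambda^k\Lambda^3\otimes\Bbbk.\qquad∎$$

*Proof of Corollary 4.* For 1, take $\Bbbk=\mathbb F_p$, or take $\Bbbk=\mathbb Z$ and tensor with $\mathbb Q$. In the stated range, $\Delta$ acts on dimensions as the finite difference operator. If $\ell=0$ in $K$, the leading term is that of $\binom{\binom{2g}3}{k}$.

For 2, the torsion subgroups form an FI-finite functor by Lemma 1.5, so they have bounded exponent in large genus. The finitely many remaining genera contribute finite groups.

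For 3, invert $\ell$ in (1). The abutment becomes constant, since $BV$ is $\mathbb Z[1/\ell]$-acyclic. Suppose that $\mathcal H_t[1/\ell]\in\mathcal Pol_0$ for $t<k$. Then $B_0\mathcal H_k[1/\ell]\in\mathcal Pol_0$. Applying Proposition 2.5(3) successively for $d=3k,\dots,1$ gives $\mathcal H_k[1/\ell]\in\mathcal Pol_0$.

Thus $\Delta\mathcal H_k[1/\ell]$ is stably zero. Its transition maps are injective from genus $300^{k+1}$, so it vanishes there. This proves stability.

By Proposition 2.5(3), $G_\infty$ acts trivially on $H_*(\Gamma_\infty(\ell);\mathbb Z[1/\ell])$. Zeeman's comparison theorem, applied to $B\mathrm{Mod}_\infty\to BG_\infty$ and its plus construction, identifies the homology of the two fibres. ∎

## 5. The Church–Farb conjecture

**Convention.** In this section $\ell=p$ is prime. We use the representation theory recalled in A.6.

Let $\mathrm{Sym}_d$ be the rational vector space of symmetric functions of degree $\le d$. For $f\in\mathrm{Sym}_d$, substituting $\Lambda^iV_g$ for the elementary function $e_i$ gives an element $f(V_g)$ of the rational Grothendieck group of $\mathbb F_p[G_g]$.

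### 5.1. Preliminaries

**Lemma 5.1.** *Let $M\in\mathcal Pol_d$ be FI-finite, with values in finite $p$-groups. There is an $f\in\mathrm{Sym}_d$ such that $[M(V_g)]=f(V_g)$ for all large $g$.*

*Proof.* The exponent of $M$ is bounded. Filtering by the $p^iM$, we may assume $pM=0$. By Lemma 1.5, $M$ is polynomial of degree $\le d$ from some genus, so $\dim M(V_g)=O(g^d)$.

Let $L_g(\lambda)$ be a composition factor, with $\lambda$ restricted and $g$ large. If $\lambda$ has $t>d$ parts, its Weyl orbit has at least $2^t\binom gt\ge\binom g{d+1}$ elements, which is too many. This leaves finitely many restricted $\lambda$. For each of them $(1^{|\lambda|})$ is a weight, so $\dim L_g(\lambda)\ge\binom g{|\lambda|}$. Hence $|\lambda|\le d$.

It follows that the affine space $X_g=\{f\in\mathrm{Sym}_d:f(V_g)=[M(V_g)]\}$ is nonempty for large $g$.

Let $m>d$ be prime to $p$, and let $\sigma$ permute the planes of $V_m$ cyclically. Let $s\in G_g$ have order prime to $p$. Filter $M(V_m\oplus V_g)$ by the sums of the images of $M(V_1^{\oplus I}\oplus V_g)$ with $|I|\le j$. The $j$-th graded piece is a quotient of $\bigoplus_{|I|=j}\Delta^jM(V_g)$. It equals this sum for large $g$, because
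$$\dim M(V_{m+g})=\sum_{j\le d}\binom mj\dim\Delta^jM(V_g).$$

For $0<j\le d$, the element $\sigma\oplus s$ permutes the summands without fixing any. So the Brauer character of $M(V_{m+g})$ at $\sigma\oplus s$ equals that of $M(V_g)$ at $s$.

The same identity holds for every $f\in\mathrm{Sym}_d$, since $\det(1+x\sigma)=(1-(-x)^m)^2$ is $1$ modulo $x^{d+1}$. Therefore $X_{m+g}\subset X_g$. Every large integer is a sum of such integers $m$. Choosing a large $g_0$ with $\dim X_{g_0}$ minimal, we get $X_g=X_{g_0}$ for all sufficiently large $g$. ∎

The next proof uses integer-valued structure constants, an idea that Harman [Ha] applied to symmetric groups.

**Lemma 5.2.** *Let $q$ be a power of $p$ with $2q>d$, and let $f\in\mathrm{Sym}_d$. For $g\ge2d$, the multiplicities of the simple $G_g$-modules in $f(V_g)$ depend only on $g$ modulo $q$.*

*Proof.* For $|\lambda|\le d$, put $E^\lambda=\bigotimes_i\Lambda^{\lambda_i'}(\mathbb Z^{2g})$, where $\lambda'$ is the conjugate partition. Let $\mathcal A_g$ be the ring of integral endomorphisms of $\bigoplus_\lambda E^\lambda$ that commute with $Sp_{2g}(\mathbb Q)$.

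By classical invariant theory, $\mathcal A_g\otimes\mathbb Q$ has a basis of antisymmetrized Brauer diagrams that is independent of $g\ge2d$. A matrix coefficient of a diagram involves at most $2d$ planes and does not depend on $g$. So the lattice $\mathcal A_g$ is also independent of $g$.

Composing two diagrams creates at most $d/2$ loops, each contributing $\pm2g$. In a fixed basis of the lattice, the structure constants are thus integer-valued polynomials in $g$ of degree $<q$. By Lucas's theorem they are $q$-periodic modulo $p$. So $\mathcal A_g\otimes\overline{\mathbb F}_p$, with the idempotents projecting onto the $E^\lambda$, depends only on $g$ modulo $q$.

The modules $E^\lambda\otimes\overline{\mathbb F}_p$ are tilting for the algebraic group, and Hom spaces between tilting modules have the same dimension as in characteristic zero. Hence $\mathcal A_g\otimes\overline{\mathbb F}_p$ is their full endomorphism algebra. It is a Ringel dual of the category of modules whose composition factors satisfy $|\lambda|\le d$.

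The dominance order on these weights does not depend on $g$. The indecomposable tilting module labelled $\lambda$ is the only summand of $E^\lambda\otimes\overline{\mathbb F}_p$ that does not occur for any $\mu<\lambda$. So our isomorphisms of algebras preserve the labels. By Ringel duality, the decomposition numbers $[W_g(\mu):L_g(\lambda)]$ of the Weyl modules, for $|\mu|\le d$, are $q$-periodic.

The character of $L_g(\lambda)$ is therefore given by a function $f_{\lambda,g}\in\mathrm{Sym}_{|\lambda|}$ that depends only on $g$ modulo $q$. These functions form a basis of $\mathrm{Sym}_d$, in which we expand $f$.

It remains to restrict to the finite group. If $\lambda$ is not restricted, write $\lambda=\sum p^i\lambda^{(i)}$ with each $\lambda^{(i)}$ restricted. By Steinberg's theorem, we may replace $f_{\lambda,g}$ by $\prod_if_{\lambda^{(i)},g}$, which has smaller degree. Induction on the degree concludes the proof. ∎

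### 5.2. Main result

*Proof of Theorem 5.* Let $M$ be the functor given by any of the three readings. It is a subquotient of $\mathcal H_k$, with $\Bbbk=\mathbb F_p$ or $\mathbb Z$. By Theorem 3 and Lemma 1.5, it is FI-finite and polynomial of degree $\le3k$ from some genus. This gives injectivity and generation. Lemmas 5.1 and 5.2 give periodicity, which proves 1.

Now let $p=3$ and $k=2$. We have $M\equiv_6\Lambda^2\Lambda^3$ in each reading. For coefficients $\mathbb F_3$, this is Theorem 3. For coefficients $\mathbb Z$, that theorem shows that $3\mathcal H_2\in\mathcal Pol_5$, since $3$ kills $\Lambda^2\Lambda^3$. So both $\mathcal H_2/3$ and the $3$-primary torsion agree with $\mathcal H_2$ modulo $\mathcal Pol_5$.

Thus $M$ and $\Lambda^2\Lambda^3$ have isomorphic subquotients, with all remaining pieces in $\mathcal Pol_5$. These pieces are FI-finite, so Lemma 5.1 applies to them. The character of $\Lambda^2\Lambda^3$ is the sum of Schur functions $s_{(2,2,1,1)}+s_{(1^6)}$. Hence, for some fixed $f\in\mathrm{Sym}_5$ and all large $g$,
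$$[M(V_g)]=[W_g(2,2,1,1)]+[W_g(1^6)]+f(V_g).$$

We count trivial factors in the three terms. The composition factors of the two Weyl modules satisfy $\lambda_1\le2$. They are restricted, so we may count them over the algebraic group.

- The contribution of $f(V_g)$ is $3$-periodic, by Lemma 5.2.
- The module $W_g(2,2,1,1)$ contributes nothing. Adding $(2,2,1,1)$ to $\rho=(g,g-1,\dots,1)$ replaces the entries $\{g,g-3\}$ by $\{g+2,g+1\}$. This always changes the number of entries divisible by $3$, so the linkage principle excludes a trivial factor.
- By the Premet–Suprunenko theorem, $W_g(1^6)$ contributes $1$ if $g+1\equiv3,4,5\pmod9$, and $0$ otherwise.

The total has period $9$, and it does not have period $3$. ∎

# Appendix. Results quoted

**Theorem A.1** (FI-modules).

1. ([CE, Theorem E].) *Let $M\subset N$ be FI-modules generated in degree $\le D$, with $N$ torsion-free. For $n>2D$ and $a\le n$,*
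$$M_{[n]}\cap\sum_{i\le a}N_{[n]\setminus\{i\}}=\sum_{i\le a}M_{[n]\setminus\{i\}}.$$
2. ([CEFN, Theorem A].) *Over a noetherian ring, submodules of finitely generated FI-modules are finitely generated.*

**Theorem A.2** (Connectivity).

1. ([MvdK, Theorem 7.4].) *The semi-simplicial set whose $(i-1)$-simplices are the morphisms $V_i\to V_g$ is $\lfloor(g-5)/2\rfloor$-connected.*
2. ([HV]; see also [PS], [Pu1].) *The complex of disjoint one-holed tori in $\Sigma_g$, tethered to a boundary interval, is $\lfloor(g-3)/2\rfloor$-connected. Its $(i-1)$-simplices form the $\mathrm{Mod}_g$-set $\mathrm{Mod}_g/\mathrm{Mod}_{g-i}$.*

**Theorem A.3** ([Ga, §1.1]). *The group $H_k(\Gamma_g(0);\mathbb Z)$ is finitely generated for $g\ge k+2$.*

**Theorem A.4** ([GRW, Theorem 1.5]). *Let $\mu:H_1(\Sigma_a;\mathbb Z)\to A$ be surjective, and extend it by zero to $\Sigma_{a+g}$. The Pontryagin–Thom map*
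$$\operatorname*{hocolim}_gB\,\mathrm{Stab}_{\mathrm{Mod}_{a+g}}(\mu)\longrightarrow\Omega_0^\infty(MTSO(2)\wedge BA_+)$$
*is a homology isomorphism.*

This is the case of dimension $2$ and tangential structure $BSO(2)\times BA\to BO(2)$, restricted to one component. Surjectivity of $\mu$ is the required $1$-connectivity. The moduli spaces are the displayed classifying spaces, because both $\mathrm{Diff}_\partial(\Sigma_g)$ and $\mathrm{Map}_\partial(\Sigma_g,BA)$ have contractible components.

**Theorem A.5** (Symplectic groups).

1. ([BMS].) *For $g\ge2$, every finite quotient of $Sp_{2g}(\mathbb Z)$ factors through some $Sp_{2g}(\mathbb Z/m)$.*
2. ([Wo]; [Go] in characteristic $2$.) *Over a finite field, every symplectic transformation is a product of two involutions that multiply the form by $-1$. In particular, such an involution conjugates it to its inverse.*

**A.6. Representations of $Sp_{2g}$ in characteristic $p$.** We write $W_g(\lambda)$ and $L_g(\lambda)$ for the Weyl module and the simple module of highest weight $\lambda$. A partition is *restricted* if $\lambda_i-\lambda_{i+1}<p$ for all $i$. For Steinberg's theorems and tilting modules we refer to [Ja], and for Ringel duality to [Ri]. We also use the following facts.

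1. Exterior powers of the standard module, and their tensor products, are tilting [Mc].
2. For $g\ge|\lambda|$, the character of $W_g(\lambda)$ is given by a symmetric function independent of $g$, equal to $s_\lambda$ plus terms of lower degree [KT]. By unitriangularity, the character of $L_g(\lambda)$ comes from $\mathrm{Sym}_{|\lambda|}$.
3. For $\lambda$ restricted and $g\ge|\lambda|$, the simple $GL_g$-module of highest weight $\lambda$ has the weight $(1^{|\lambda|})$ [Gr, §6.4]. So does $L_g(\lambda)$, by restriction to the Levi subgroup $GL_g$.
4. (Linkage [Ja, II.6].) If $L_g(\mu)$ occurs in $W_g(\lambda)$, then $\mu+\rho$ and $\lambda+\rho$ agree modulo $p$ up to a signed permutation.
5. ([PrS].) For $p$ odd, $j$ fixed and $g$ large, the trivial module occurs in $W_g(1^{2j})$ at most once. It occurs exactly when every nonzero base-$p$ digit of $j$ equals the corresponding digit of $g+1$.
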